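\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\real{{\mathbb R}}
\def\integer{{\mathbb Z}}
\def\torus{{\mathbb T}}
\def\bA{{\mathbf A}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\la{\langle}
\def\ra{\rangle}
\def\jD{\langle D\rangle}
\def\Op{\operatorname{Op}}

\begin{document}

\title[Three-dimensional standing waves on deep water]
{Three-dimensional standing gravity waves on infinitely deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

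\begin{abstract}
We consider the irrotational motion of a perfect fluid under gravity, without surface tension, in a rectangular basin of infinite depth. We prove that, for every aspect ratio, the linear mode $\cos t\,\cos\alpha x_1\cos\beta x_2$ continues to $C^\infty$ time-periodic solutions of the full free boundary problem. The solutions exist for all small amplitudes outside a set whose measure in $(0,\rho)$ is smaller than any power of $\rho$, and they have an asymptotic expansion to all orders. The existence of standing gravity waves on deep water was known only for two-dimensional flows, by a theorem of Iooss, Plotnikov and Toland.

The problem has small divisors, the linearization at rest has an infinite dimensional kernel, and the amplitude is the only parameter. We construct a formal solution and correct it with an a-posteriori theorem. The linearized operator is not reduced to constant coefficients. We find instead an elliptic operator which commutes with it up to a smoothing error, and we show that its small eigenvalues are increasing functions of the amplitude.
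\end{abstract}

\maketitle

\section{Introduction}

A standing wave is a time-periodic oscillation of a heavy fluid between vertical walls. Perturbative expansions for these waves are classical (\cite{PP52,SW81,AT87}), but existence proofs meet small divisors. For two-dimensional flows, existence has been established in the following cases:
\begin{itemize}
\item gravity waves in finite depth -- see \cite{PT01}, and \cite{BBHM18} for quasi-periodic waves;
\item gravity waves in infinite depth, where infinitely many linear modes resonate -- see \cite{IPT05};
\item waves with surface tension -- see \cite{AB15,BM20}.
\end{itemize}

In this paper we construct three-dimensional standing gravity waves in infinite depth (see Theorem~\ref{main}). The basin is an arbitrary rectangle. No arithmetic condition is imposed on its sides, and the square is included.

\subsection{Waves in three dimensions}

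Three-dimensional standing waves were computed to third order in \cite{VK62}. They were studied on deep water by weakly nonlinear and numerical methods in \cite{Oka85,BS95}, and accurate computations at finite amplitude are in \cite{RW13}. As far as we know, no proof of their existence has been published. A recent survey of the rigorous theory is \cite{Ber25}.

The rigorous results on three-dimensional gravity waves concern traveling waves. Steady doubly periodic waves on deep water were constructed in \cite{IP09}. The paper \cite{FMT25} constructs quasi-periodic traveling waves in finite depth, for generic lattices and most depths. It uses the depth to impose non-resonance conditions and the conservation of momentum to reduce the linearized operator to constant coefficients. It also requires the excited wave vectors to have different lengths. None of this is available here: a standing wave is made of four wave vectors of the same length, it is not invariant under any continuous group of translations, and there is no depth to vary.

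\subsection{Description of the set up}

Fix $\alpha,\beta>0$ with $\alpha^2+\beta^2=1$, and let
$\torus^2=\real^2/(\frac{2\pi}{\alpha}\integer\times\frac{2\pi}{\beta}\integer)$.
The fluid occupies the region $\{x\in\torus^2,\ x_3<\eta(t,x)\}$, gravity is equal to $1$, and $\psi$ is the trace of the velocity potential on the surface. The equations of motion are (\cite{Zak68,CS93,Lan13})
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi\ ,\qquad
\psi_t=-\eta-\frac{|\nabla\psi|^2}{2}
+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}\ .
\end{equation}
Here $G(\eta)$ is the Dirichlet--Neumann operator: $G(\eta)\psi$ is $\sqrt{1+|\nabla\eta|^2}$ times the outer normal derivative of the harmonic extension of $\psi$ with finite energy. A solution which is even in $x_1$ and in $x_2$ describes a flow in the basin $[0,\pi/\alpha]\times[0,\pi/\beta]$ with impermeable walls. We look for solutions of frequency $\omega$ close to $1$, with
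\[
\eta\simeq\eps\cos(\omega t)\,\varphi(x)\ ,\qquad \varphi(x)=\cos\alpha x_1\cos\beta x_2\ .
\]

The proof has three ingredients.
\begin{itemize}
\item[$(i)$] A formal solution to all orders in $\eps$. It exists because a certain quadratic form on the infinite dimensional kernel is non-degenerate for every $\alpha$. The computation is a version for standing waves of that of \cite{LHP62}.

\item[$(ii)$] An inverse of the linearized operator, with a fixed loss of derivatives, for most $\eps$. In Lagrangian coordinates the linearized equation is generated by an operator of order $1/2$. For such equations, averaging in time gains regularity (\cite{Mon19,BGMR21}). We use the expansion of Magnus \cite{Mag54} to obtain an almost conserved elliptic operator. The measure of the bad parameters is estimated by monotonicity, as in \cite{BB13}. In our problem the monotonicity comes from a competition between two effects of order $\eps^2$. The standing wave changes the frequencies of the short waves that ride on it, but its own frequency decreases by a larger relative amount.

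\item[$(iii)$] An a-posteriori theorem, which produces exact solutions near sufficiently accurate approximate ones. As in \cite{CW93}, the iteration takes place on shrinking complex neighborhoods of the good parameters. Applying such a theorem to truncations of high order of a formal series makes the excluded set smaller than any power; this technique is used in \cite{JLZ99,CCL15}.
\end{itemize}

Sections~\ref{sec:def} and~\ref{sec:eq} contain the definitions and the functional equation. The main result is stated in Section~\ref{sec:main}. In Section~\ref{sec:KAM} we deduce the a-posteriori theorem from a linear statement, Proposition~\ref{prop:inverse}. The two parts of the main result are proved in Sections~\ref{sec:A} and~\ref{sec:B}. Sections~\ref{sec:nf}--\ref{sec:inv} prove Proposition~\ref{prop:inverse}.

\section{Some definitions}\label{sec:def}

\subsection{Norms}
Let $\torus^3=(\real/2\pi\integer)\times\torus^2$, with variables $(\theta,x)$ or $(\theta,y)$. The harmonics are $e^{i(j\theta+k\cdot x)}$, where $j\in\integer$ and $k=(m\alpha,n\beta)$ with $m,n\in\integer$. The degree of a trigonometric polynomial is the largest $|(j,k)|$ in its spectrum. We put
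\[
\Sigma=\{(\pm\alpha,\pm\beta)\}\ ,\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\ ,
\]
so that $\varphi=\frac14\sum_{\kappa\in\Sigma}e^{i\kappa\cdot x}$.

We denote by $\la f\ra$ the average over $\torus^3$ and by $\overline f$ the average over $\theta$. We write $\la f,g\ra=\la f\cdot g\ra$, and $E^\top$ is the transpose of an operator $E$ for this pairing. The norms of $L^2(\torus^3)$ and $H^s(\torus^3)$ are $\|\cdot\|$ and $\|\cdot\|_s$. The multipliers $|D|$ and $\jD=(1+|D|^2)^{1/2}$ act on the space variables only. For $N\ge1$ and integers $s\ge0$ we set
\[
\|f\|_{s,N}=\big\|(1+|D_{\theta,x}|/N)^sf\big\|\ ,\qquad
|f|_{s,N}=\big\|(1+|D|/N)^sf\big\|\ .
\]
All constants may depend on $\alpha$.

\subsection{Operators depending on the surface}
Let $\Psi^m$ be the Fr\'echet space of $\theta$-dependent operators on $\torus^2$, scalar or $2\times2$, such that $Ee^{ik\cdot y}=a(\theta,y,k)e^{ik\cdot y}$ with
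$|\partial_{\theta,y}^\gamma\triangle_k^\iota a|\le C_{\gamma,\iota}(1+|k|)^{m-|\iota|}$.
Here $\triangle_k$ denotes finite differences. We use the following standard facts (\cite{RT10}). Products and transposition are continuous. The symbol of a product is the product of the symbols up to one order lower. Operators in $\Psi^0$ are bounded on $L^2$.

An element of $\Psi^0$ which is invertible on $L^2$ has its inverse in $\Psi^0$ (\cite{Bea77}). By Cauchy's formula, entire functions therefore act holomorphically on $\Psi^0$.

If a scalar symbol $a$ is even and homogeneous in $k$, we set it equal to $0$ at $k=0$, and $\Op(a)$ denotes the symmetric part of the corresponding operator.

A $2\times2$ operator splits as $E=E^++E^-$, where $E^+$ commutes and $E^-$ anticommutes with $J$. Operators commuting with $J$ have the form $E_1+JE_2$ with scalar $E_1,E_2$. Hence \emph{the commutator of two of them gains one order}.

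Our operators depend on data $b=(\xi,\zeta,\sigma,\omega)$, where $\xi=(\xi^1,\xi^2)$, $\zeta$, $\sigma$ are smooth functions on $\torus^3$ and $\omega$ is a number. For real data, $y\mapsto(y+\xi,\zeta)$ parameterizes the surface. Let $b_0=(0,0,1,1)$.

\begin{definition}
An \emph{admissible operator of order $m$} is a map $b\mapsto E(b)\in\Psi^m$, defined on a complex $C^\infty$ neighborhood of $b_0$, which is holomorphic (that is, continuous and holomorphic on complex lines) and commutes with the translations of $\torus^3$.
\end{definition}

All our estimates of high derivatives come from one observation. If $\Xi$ is a holomorphic map which commutes with translations, then $\partial^\gamma\Xi(v)$ is a finite sum of terms
\begin{equation}\label{chain}
d^j\Xi(v)[\partial^{\gamma_1}v,\dots,\partial^{\gamma_j}v]\ ,\qquad \gamma_1+\dots+\gamma_j=\gamma\ .
\end{equation}
By continuity, a given seminorm of $\Xi$ is bounded on some $C^r$ ball. By the Cauchy inequalities, every $d^j\Xi$ is then bounded on the ball of half the radius, \emph{with the same $r$}.

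\begin{lemma}\label{lem:scale}
Let $E$ be admissible of order $m$, and let $t\in\real$. There are $r$ and $\delta>0$ such that, if
\begin{equation}\label{regular}
\|b-b_0\|_{C^r}\le\delta\ ,\qquad \|\partial^\gamma b\|_{C^r}\le C_\gamma N^{|\gamma|}\quad\text{for all }\gamma\ ,
\end{equation}
then for all $s,j$
\[
|\jD^t(N^{-j}\partial_\theta^jE)z|_{s,N}\le C_{s,j}|\jD^{t+m}z|_{s,N}\ .
\]
The same holds with $\|\cdot\|_{s,N}$. The constants depend on $b$ and $N$ only through the $C_\gamma$.
\end{lemma}

\begin{proof}
The operator norm of $\jD^tE\jD^{-t-m}$ is a continuous seminorm on $\Psi^m$. By \eqref{chain}, its value on $\partial^\gamma E$ is $O(N^{|\gamma|})$. The claim follows from the Leibniz rule.
\end{proof}

\subsection{The Dirichlet--Neumann operator}

\begin{lemma}\label{lem:DN}
There are a symmetric admissible operator $\Lambda$ of order $1$ and a symbol $\lambda$, holomorphic in $b$, even and homogeneous of degree $1$ in $k$, such that $\Lambda-\Op(\lambda)$ is admissible of order $0$. For real data, with $Y=y+\xi$ and $\eta\circ Y=\zeta$, they are given by
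\begin{align}
\Lambda w&=\det\nabla Y\ \big(G(\eta)(w\circ Y^{-1})\big)\circ Y\ ,\nonumber\\
\lambda&=\det\nabla Y\,\big((1+|\nabla\eta|^2)|k'|^2-(\nabla\eta\cdot k')^2\big)^{1/2}\ ,\label{lambda}
\end{align}
where $k'=(\nabla Y)^{-\top}k$ and $\nabla\eta$ is evaluated at $Y$.
\end{lemma}

\begin{proof}
This is classical for real data, and we check that the usual construction allows complex ones. By the chain rule it suffices to work at fixed $\theta$. Let $\vartheta(y_3)$ be a cut-off equal to $1$ on $[-1,0]$ and to $0$ below $-2$. Put
\[
X=(y,y_3)+\vartheta(y_3)(\xi,\zeta)\ ,\qquad
\cQ=\det\nabla X\,(\nabla X)^{-1}(\nabla X)^{-\top}\ .
\]
If $(\xi,\zeta)$ is small in $C^1$, the matrix $\cQ$ is close to the identity. By the Lax--Milgram lemma, the equation $\operatorname{div}(\cQ\nabla\phi)=0$ in $\{y_3<0\}$ has a unique solution of finite energy with trace $w$. Let $\Lambda w$ be its conormal derivative. Then $\Lambda$ is symmetric, commutes with translations, has holomorphic matrix elements, and is as stated for real data. It remains to bound its symbol locally uniformly in $b$.

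For $y_3>-1$ the coefficients do not depend on $y_3$. Conjugated by $e^{ik\cdot y}$, the elliptic operator becomes $\mathcal P_2+\mathcal P_1+\mathcal P_0$, where $\mathcal P_j$ is homogeneous of degree $j$ in $(k,\partial_{y_3})$ and
\[
\mathcal P_2=\cQ_{33}\partial_{y_3}^2+2i\sum_{a\le2}\cQ_{3a}k_a\,\partial_{y_3}-\sum_{a,a'\le2}\cQ_{aa'}k_ak_{a'}\ .
\]
One characteristic root $\mu(y,k)$ has real part at least $|k|/2$, and the other has real part at most $-|k|/2$. Take $\phi_0=e^{\mu y_3}$, $\phi_{-1}=0$, and solve
\[
\mathcal P_2\phi_j=-\mathcal P_1\phi_{j-1}-\mathcal P_0\phi_{j-2}\ ,\qquad \phi_j|_{y_3=0}=0\ ,
\]
with $\phi_j$ equal to $e^{\mu y_3}$ times a polynomial in $y_3$. Then $\phi_j$ is homogeneous of degree $-j$ in $(k,1/y_3)$. The function $\vartheta(2y_3)e^{ik\cdot y}\sum_{j<n}\phi_j$ solves the equation up to a compactly supported error which is $O(|k|^{s+2-n})$ in $H^s$.

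By elliptic regularity, the symbol of $\Lambda$ is a sum of homogeneous terms of degrees $1,0,\dots,2-n$, plus a remainder which is $O(|k|^{s+4-n})$ in $C^s(\torus^2)$. Each of these bounds involves finitely many derivatives of $b$. Since $n$ is arbitrary, every seminorm is locally bounded. The leading term is
$\lambda=(\cQ_{33}\sum\cQ_{aa'}k_ak_{a'}-(\sum\cQ_{3a}k_a)^2)^{1/2}$, which is \eqref{lambda} for real data.
\end{proof}

\section{The functional equation and its symmetries}\label{sec:eq}

Let $\theta=\omega t$ and $u=(\eta,\psi)$. The periodic solutions of \eqref{ww} are the critical points of the action
$\la\frac12\eta^2+\frac12\psi G(\eta)\psi-\omega\psi\eta_\theta\ra$.
We tie the frequency to the amplitude by setting
\begin{equation}\label{omega}
\omega=1+\omega_2\eps^2\ ,\qquad
\omega_2=-\frac{2+\Upsilon(\alpha)+\Upsilon(\beta)}{32}\ ,
\end{equation}
where
\[
\Upsilon(a)=\frac{1-a}{2-a}\,(3a^4+5a^3-3a^2-3a+2)\ .
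\]
Denoting the gradient of the action by $F$, we have to solve
\begin{equation}\label{eq}
F(\eps,u)\equiv\omega J\partial_\theta u+
\begin{pmatrix}\eta+\frac12|\nabla\psi|^2-\frac12(1+|\nabla\eta|^2)B^2\\ G(\eta)\psi\end{pmatrix}=0\ .
\end{equation}
Here and below
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}\ ,\qquad V=\nabla\psi-B\nabla\eta
\]
are the vertical and horizontal velocities at the surface.

Let $\cX$ be the space of real $u\in C^\infty(\torus^3)$ with the following symmetries:
\begin{itemize}
\item[\bf S1] $\eta$ is even and $\psi$ is odd in $\theta$;
\item[\bf S2] $u$ is even in $x_1$ and in $x_2$;
\item[\bf S3] $u$ is invariant under the translations by $(\pi,\frac\pi\alpha,0)$ and $(\pi,0,\frac\pi\beta)$.
\end{itemize}
The last condition means that the harmonics of $u$ satisfy $j\equiv m\equiv n \pmod 2$. The map $F(\eps,\cdot)$ preserves $\cX$. We denote by $\cT$ the trigonometric polynomials in $\cX$. The linear mode is
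\[
u_1=(\cos\theta,-\sin\theta)\,\varphi\in\cT\ .
\]

By Lemma~\ref{lem:DN} with $\xi=0$, the maps $F$, $B$, $V$ are holomorphic and commute with translations. We fix an integer $s_0$ and $\delta_0>0$ such that $F$ is bounded in $L^2$ for complex $|\eps|<1$ and smooth complex $u$ with $\|u\|_{s_0}<4\delta_0$.

\section{Statement of the main result, Theorem~\ref{main}}\label{sec:main}

\begin{theorem}\label{main}
Let $\alpha,\beta$ be any positive numbers with $\alpha^2+\beta^2=1$, and let $\omega$ be given by \eqref{omega}.

\medskip
A) We have $\omega_2\le-5/72$. There is a unique sequence $u_2,u_3,\ldots\in\cT$ such that $\sum_{n\ge1}\eps^nu_n$ solves \eqref{eq} as a formal power series. That is, the truncations $u^{[\le n]}=\sum_{j=1}^n\eps^ju_j$ satisfy, for small complex $\eps$,
\begin{equation}\label{formal}
\|F(\eps,u^{[\le n]})\|\le C_n|\eps|^{n+1}\ .
\end{equation}

\medskip
B) There are a Borel set $\cG\subset(0,1)$ and, for every $\eps\in\cG$, a function $u_\eps\in\cX$ such that $u_\eps(\omega t,x)$ is a $C^\infty$ solution of \eqref{ww}. For all $n$, $s$ and all $\rho\in(0,1)$, $\eps\in\cG$,
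\[
\operatorname{meas}\big((0,\rho)\setminus\cG\big)\le C_n\rho^n\ ,\qquad
\|u_\eps-u^{[\le n]}\|_s\le C_{n,s}\,\eps^{n+1}\ .
\]
\end{theorem}

\begin{remark}
After rescaling space and time, Theorem~\ref{main} applies to every mode $\cos(m\pi x_1/\ell_1)\cos(n\pi x_2/\ell_2)$, $m,n\ge1$, of every basin $[0,\ell_1]\times[0,\ell_2]$. The modes with $mn=0$ are two-dimensional and are those of \cite{IPT05}. For $\alpha=\beta$ one finds $\omega_2\simeq-0.0752$. We make no claim about the excluded amplitudes, or about stability.
\end{remark}

\section{A quantitative a-posteriori theorem}\label{sec:KAM}

The following statement is proved in Sections~\ref{sec:nf}--\ref{sec:inv}. It refers to the truncation $u^{[\le3]}$ of part A), whose proof does not depend on this section.

\begin{proposition}\label{prop:inverse}
There are $\eps_0>0$, integers $r_0\ge s_0$ and $\nu$, and constants $C_s$ with the following property. Let $I\subset[N^{-1/2},\eps_0]$ be an interval. Let $u(\eps)\in\cT$ be a $C^2$ family of degree at most $N$ such that
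\begin{equation}\label{near}
\|\partial_\eps^j(u-u^{[\le3]})\|_{r_0}\le\eps^{3-j}\qquad(\eps\in I,\ j=0,1,2)\ .
\end{equation}
Then, for $\eps\in I$ outside a set of measure at most $N^{-1}$, the operator $L(\eps)=d_uF(\eps,u(\eps))$ is a bijection of $\cX$, and
\[
\|L(\eps)^{-1}f\|_{s,N}\le C_sN^\nu\|f\|_{s+\nu,N}\qquad\text{for all }s\ .
\]
\end{proposition}

We may assume $\eps_0\le1/4$. Put $\chi=4s_0+2\nu+3$ and $d_0=\chi(r_0+1)+\nu+5$. For a compact interval $I$, let $U_I$ be the open complex disc of radius $|I|$ centered at the midpoint of $I$.

\begin{theorem}\label{KAM}
For every integer $d\ge d_0$ there is $N_*(d)$ with the following property. Let $N\ge N_*(d)$ be a power of $4$, and let $I\subset[N^{-1/2},\eps_0]$ be a compact interval of length $N^{-1/2}$. Assume that a family $u(\eps)$ satisfies:
\begin{itemize}
\item[\bf H1] $u$ is holomorphic on $U_I$ and real on $I$, it takes values of degree at most $N$ in the complexification of $\cT$, and $\|u\|_{s_0}\le\delta_0/2$;
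\item[\bf H2] \eqref{near} holds with the right hand side divided by $2$;
\item[\bf H3] $\|F(\eps,u(\eps))\|\le N^{-d}$ on $U_I$.
\end{itemize}
Then there is a compact set $\cG_I\subset I$, with $\operatorname{meas}(I\setminus\cG_I)\le2N^{-1/2}|I|$, such that \eqref{eq} has a solution $u_\eps\in\cX$ for each $\eps\in\cG_I$. Moreover,
\[
\|u_\eps-u(\eps)\|_s\le C_sN^{-1}\qquad\text{if }\chi s+\nu+3\le d\ .
\]
\end{theorem}

\begin{proof}
\emph{The iterative step.} In this step we use {\bf H3}, \eqref{near}, and {\bf H1} with $\delta_0$ in place of $\delta_0/2$. Let $N_+=N^\chi$, and divide $I$ into closed intervals $I'$ of length $N_+^{-1/2}$. We keep $I'$ if it contains a point $\eps_*$ at which the conclusion of Proposition~\ref{prop:inverse} holds. The other intervals have total length at most $N^{-1}=N^{-1/2}|I|$. If $I'$ is kept, we define on $U_{I'}$
\[
v_0=u\ ,\qquad f_j=F(\eps,v_j)\ ,\qquad v_{j+1}=v_j-L(\eps_*)^{-1}f_j\ .
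\]

Write $g=\cO(\varrho)$ if $\|g\|_{s,N}\le C_s\varrho$ on $U_{I'}$ for every $s$. These constants may depend on $d$ and $j$, but not on $N$, $I$ or $u$. Suppose that
\begin{equation}\label{class}
\|v\|_{s_0}\le2\delta_0\ ,\qquad\|\partial^\gamma v\|_{s_0}\le C_\gamma N^{|\gamma|}\quad\text{for all }\gamma\ .
\end{equation}
Then \eqref{chain} gives $F(\eps,v)=\cO(1)$. It also shows that the second differential of $F$ at $(\eps,v)$ maps increments $\cO(\varrho)$, $\cO(\varrho')$ to $\cO(N^{2s_0}\varrho\varrho')$.

The function $u$ satisfies \eqref{class}, because its degree is at most $N$. From {\bf H3} and $\|f_0\|_{s,N}\le\|f_0\|^{1-1/d}\|f_0\|_{ds,N}^{1/d}$ we get $f_0=\cO(N^{1-d})$. The Cauchy inequality on $U_I$ gives $u(\eps)-u(\eps_*)=\cO(N^{(1-\chi)/2})$.

Suppose that $f_i=\cO(N^{1-d-i})$ for $i\le j$. Then $v_{i+1}-v_i=\cO(N^{\nu+1-d-i})$ for $i\le j$, so $v_0,\dots,v_{j+1}$ satisfy \eqref{class} when $N$ is large. With $w=v_{j+1}-v_j$ we have
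\begin{align*}
f_{j+1}&=\int_0^1\big(d_uF(\eps,v_j+tw)-d_uF(\eps_*,u(\eps_*))\big)w\,dt\\
&=\cO\big(N^{2s_0+\nu}(N^{(1-\chi)/2}+N^{\nu+1-d})N^{1-d-j}\big)=\cO(N^{-d-j})\ .
\end{align*}
Thus $f_j=\cO(N^{1-d-j})$ for all $j\le j_*=\chi(d+1)$.

Let $u_+$ be the truncation of $v_{j_*}$ to degree $N_+$. By \eqref{class}, $\|v_{j_*}-u_+\|_{s_0}\le C_s(N/N_+)^s$ for every $s$. Hence, if $N\ge N_*(d)$, we have on $U_{I'}$
\begin{equation}\label{step}
\|F(\eps,u_+)\|\le N_+^{-d-1}\ ,\qquad \|u_+-u\|\le N^{\nu+2-d}\ .
\end{equation}
The family $u_+$ is holomorphic, and it is real on $I'$. Its degree is at most $N^\chi$ and $d\ge d_0$. Increasing $N_*(d)$ and using the Cauchy inequalities, we therefore get
\begin{equation}\label{step2}
\sup_{U_{I'}}\|u_+-u\|_{r_0}\le N^{-2}\ ,\qquad
\sup_{I'}\|\partial_\eps^j(u_+-u)\|_{r_0}\le N^{-2}\quad(j=1,2)\ .
\end{equation}

\emph{Convergence.} We repeat the step on each interval that is kept, with $N_n=N^{\chi^n}$ and exponents $d^{(n)}$. We take $d^{(0)}=d$. We take $d^{(n+1)}=d^{(n)}+1$ if $N_{n+1}\ge N_*(d^{(n)}+1)$, and $d^{(n+1)}=d^{(n)}$ otherwise. Then $d^{(n)}\to\infty$. The hypotheses of the step persist by \eqref{step} and \eqref{step2}, because $\sum N_n^{-2}\le2N^{-2}\le\frac12\min(\delta_0,\eps^3)$.

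Let $\cG_I$ be the set of points which lie in a kept interval of every generation. Its complement has measure at most $|I|\sum N_n^{-1/2}\le2N^{-1/2}|I|$. Each $\eps\in\cG_I$ lies in a nested sequence of kept intervals. Along this sequence, the $n$-th correction has $H^s$ norm at most $C_sN_n^{\chi s+\nu+2-d^{(n)}}$. Hence the approximations converge in every $H^s$ to a solution, which satisfies the stated bound.
\end{proof}

\section{Proof of A) in Theorem~\ref{main}}\label{sec:A}

\subsection{The kernel}
We expand
\[
F=L_0u+\omega_2\eps^2J\partial_\theta u+F_2(u,u)+F_3(u,u,u)+\cdots\ ,
\]
where $L_0u=J\partial_\theta u+(\eta,|D|\psi)$ and the $F_n$ are symmetric and multilinear. They commute with translations, so they add harmonics and preserve $\cT$. By the expansion of $G$ in \cite{CS93}, $F_2(u,u)$ and $F_3(u,u,u)$ are the gradients of
\begin{align*}
H_3&=\tfrac12\big\la\eta\,\big(|\nabla\psi|^2-(|D|\psi)^2\big)\big\ra\ ,\\
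H_4&=\tfrac12\big\la(\eta|D|\psi)\,|D|(\eta|D|\psi)+\eta^2(|D|\psi)\Delta\psi\big\ra\ .
\end{align*}
To compute $F_2$ we use the following identity. If $e,e',e''$ are eigenfunctions of $|D|$ with eigenvalues $r,r',r''$, then
\begin{equation}\label{tri}
\big\la e\,(\nabla e'\cdot\nabla e''-r'r''e'e'')\big\ra=\tfrac12\big((r'-r'')^2-r^2\big)\la ee'e''\ra\ .
\end{equation}

Let $|D|e=re$ and $\|e\|=1$. On the functions $w=(f\cos j\theta,g\sin j\theta)\,e$, with $j\ge1$ and $f,g\in\real$, the operator $L_0$ acts by the matrix
$\left(\begin{smallmatrix}1&j\\ j&r\end{smallmatrix}\right)$. If $r\ne j^2$, then
\begin{equation}\label{schur}
-\tfrac12\la L_0^{-1}w,w\ra=-\frac14\Big(f^2+\frac{(g-jf)^2}{r-j^2}\Big)\ .
\end{equation}
On the harmonics with $j=0$, $L_0$ is the identity. The kernel of $L_0$ in $\cT$ is therefore $\cK=\bigoplus_{l\ge1}\cK_l$, where
\[
\cK_l=\big\{v=(\cos l\theta,-l^{-1}\sin l\theta)\,e\in\cT\ :\ |D|e=l^2e\big\}\ .
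\]
Each $\cK_l$ is finite dimensional. It is not trivial, since it contains the mode with $m=n=l^2$. By {\bf S3}, $\cK_1=\real u_1$. For $v\in\cK_l$ we have $\la J\partial_\theta v,v\ra=-\|e\|^2$.

Let $\Pi$ be the orthogonal projection onto $\cK$. We denote by $L_0^{-1}$ the inverse of $L_0$ on the complement of $\cK$ in $\cT$. Since $(l+l')^2>l^2+l'^2$, three harmonics of $\cK$ never add up to zero. Hence
\begin{equation}\label{notriad}
\Pi F_2(v,v')=0\qquad(v,v'\in\cK)\ .
\end{equation}
For $v\in\cK$ we define
\[
Q(v)=H_4(v)-\tfrac12\la L_0^{-1}F_2(v,v),F_2(v,v)\ra\ .
\]
We also put $L_1=2F_2(u_1,\cdot)$, $w_2=-L_0^{-1}F_2(u_1,u_1)$, and
\begin{equation}\label{Mdef}
\cM=\Pi\big(\omega_2J\partial_\theta+2F_2(w_2,\cdot)+3F_3(u_1,u_1,\cdot)-L_1L_0^{-1}L_1\big)\big|_{\cK}\ .
\end{equation}
Then $\la\cM v,v\ra=\omega_2\la J\partial_\theta v,v\ra+d^2Q(u_1)[v,v]$.

\subsection{The frequency}

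\begin{lemma}\label{lem:omega}
We have $16\,Q(u_1)=\omega_2\le-5/72$.
\end{lemma}

\begin{proof}
The function $\varphi^2$ is the sum of four orthogonal eigenfunctions of $|D|$. Their eigenvalues are $r=0,2\alpha,2\beta,2$, and their squared norms are $p^2=\frac1{16},\frac1{32},\frac1{32},\frac1{64}$. We have $H_4(u_1)=\frac1{16}\sum p^2(r-1)$. By \eqref{tri}, the corresponding components of $F_2(u_1,u_1)$ are
\[
p\,\Big(\frac{r^2}{8}(\cos2\theta-1),\ \frac{2r-r^2}{4}\sin2\theta\Big)\ .
\]
Using \eqref{schur} we obtain
\[
16\,Q(u_1)=\sum p^2\Big(r-1-\frac{3r^4}{16}+\frac{r^2(1-r)^2}{4-r}\Big)=-\sum p^2\,\Upsilon(r/2)\ .
\]
Since $\Upsilon(0)=1$ and $\Upsilon(1)=0$, this is $\omega_2$.

Let $0\le a\le1$. From $3a^4\ge2a^2-\frac13$ and $a^3\ge a^2-\frac a4$ we get
\[
3a^4+5a^3-3a^2-3a+2\ge4a^2-\tfrac{17}4a+\tfrac53\ge\tfrac12\ .
\]
Moreover $(1-a)/(2-a)\ge\frac49(1-a^2)$. Hence $\Upsilon(\alpha)+\Upsilon(\beta)\ge\frac29$, which is the stated bound.
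\end{proof}

\subsection{Non-degeneracy on the kernel}

\begin{lemma}\label{lem:M}
The operator $\cM$ is a bijection of each $\cK_l$.
\end{lemma}

\begin{proof}
$\cM$ changes wave vectors by at most $2$, so it preserves each $\cK_l$. For $l=1$ we have $\la\cM u_1,u_1\ra=-\omega_2/4+12Q(u_1)=\omega_2/2\ne0$.

Let $l\ge2$, $K=l^2$ and $v=(\cos l\theta,-l^{-1}\sin l\theta)e\in\cK_l$. Let $q(e)$ be the coefficient of $t^2$ in $Q(u_1+tv)$. By Lemma~\ref{lem:omega},
\begin{equation}\label{Mlow}
\tfrac12\la\cM v,v\ra\ge\tfrac5{144}\|e\|^2+q(e)\ .
\end{equation}

\emph{Computation of $q$.} Decompose $\varphi e$ into eigenfunctions of $|D|$, with eigenvalues $r\in[K-1,K+1]$ and norms $p$. Define $c\in[-1,1]$ and $\delta\in[0,2]$ by $r^2=K^2+1+2Kc$ and $\delta=K+1-r$. Then
\begin{equation}\label{cdelta}
2(K+1)\delta-\delta^2=2K(1-c)\ .
\end{equation}
The term $H_4$ contributes to $q$ the quantity
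\begin{equation}\label{c1}
\tfrac18\sum p^2\big((K+1)r-K^2-1\big)=\tfrac18\sum p^2\big(2K-(K+1)\delta\big)\ .
\end{equation}
By \eqref{tri} and \eqref{cdelta}, the components of $2F_2(u_1,v)$ have $j=l\pm1$ and
\[
f=\pm\tfrac p2\,l(1+c)\ ,\qquad g=\tfrac p2\,j\,\big(\pm l(1-c)-\delta\big)\ .
\]
Here $r-j^2=-(\delta\pm2l)$. By \eqref{schur}, these components contribute
\begin{equation}\label{c2}
\frac18\sum p^2\Big(-K(1+c)^2+\frac12\sum_\pm\frac{(l\pm1)^2(\delta\pm2lc)^2}{\delta\pm2l}\Big)\ .
\end{equation}
Writing $\delta\pm2lc=(\delta\pm2l)\mp2l(1-c)$, we see that the inner sum equals
\[
2(K+1)\delta+8K(2c-1)+4K(1-c)^2\sum_\pm\frac{(l\pm1)^2}{\delta\pm2l}\ .
\]
By \eqref{cdelta},
\[
\sum_\pm\frac{(l\pm1)^2}{\delta\pm2l}=\frac{8K-2(K+1)\delta}{4K-\delta^2}
=\frac{3+c}2+\frac{(1+c)\delta^2}{2(4K-\delta^2)}\ .
\]
Finally, $F_2(u_1,u_1)$ and $F_2(v,v)$ have only the time frequency $0$ in common. Their time averages are $(\frac18\Delta\varphi^2,0)$ and $(\frac1{8K}\Delta e^2,0)$. Adding their contribution to \eqref{c1} and \eqref{c2}, we find
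\begin{equation}\label{qformula}
q(e)=\frac K8\sum p^2\Big(c+c^3+\frac{(1-c)^2(1+c)\delta^2}{4K-\delta^2}\Big)-\frac{\la\Delta\varphi^2,\Delta e^2\ra}{64K}\ .
\end{equation}

\emph{A lower bound for $q$.} We discard the fraction inside the sum, which is non-negative. Write $e=\sum_{|k|=K}e_ke^{ik\cdot x}$. What remains is the Hermitian form in the $e_k$ with matrix $q_{kk'}/128$, where
\[
q_{kk'}=\sum\Big(K(c+c^3)-\frac{|k-k'|^4}{8K}\Big)\ ,\qquad c=\frac{k\cdot\kappa}K\ .
\]
The sum is over the pairs $\kappa,\kappa'\in\Sigma$ with $k+\kappa=k'+\kappa'$.

Put $a=|k-k'|^2/4$ and $c'=(k+k')\cdot(\kappa+\kappa')/(4K)$. Then $c=c'-a/K$ and $c'^2\le1-a$. The involution $(\kappa,\kappa')\mapsto(-\kappa',-\kappa)$ changes the sign of $c'$. Hence $q_{kk}=0$, and
\[
|q_{kk'}|\le\#\{\text{pairs}\}\cdot\big(4a-3a^2+a^2(K^{-2}+2K^{-1})\big)\ .
\]
For a given $k=(m\alpha,n\beta)$, the non-zero entries are of two kinds.
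\begin{itemize}
\item $k-k'=2\kappa'$, with $k\cdot\kappa'=1$. There is one pair, and $a=1$. A row has at most two such entries, and it has two only if $mn=0$.
\item $k-k'=(\pm2\alpha,0)$ with $m=\pm1$, or $k-k'=(0,\pm2\beta)$ with $n=\pm1$. There are two pairs. Since $K>1$, a row has at most one such entry. If it has one, then $l,m,n$ are odd by {\bf S3}, so $K\ge9$ and $mn\ne0$.
\end{itemize}
A row with no entry of the second kind has $\sum_{k'}|q_{kk'}|\le2(1+\frac9{16})=\frac{25}8$. In the other rows $K^{-2}+2K^{-1}\le\frac14$, and $4a-\frac{11}4a^2\le\frac{16}{11}$. There the sum is at most $\frac{32}{11}+\frac54=\frac{183}{44}$. Both bounds are smaller than $\frac{40}9=128\cdot\frac5{144}$. By Schur's test and \eqref{Mlow}, $\cM$ is positive definite on $\cK_l$.
\end{proof}

\subsection{The recursion}
Write $u_n=v_n+w_n$, with $v_n=\Pi u_n$. By \eqref{notriad}, the equation of order $\eps^2$ holds exactly when $w_2$ is the function defined above. The projection on $\cK$ of the equation of order $\eps^3$ is
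\[
\omega_2J\partial_\theta u_1+\Pi\big(2F_2(u_1,w_2)+F_3(u_1,u_1,u_1)\big)=0\ .
\]
The left hand side has wave vectors of length at most $3$, so it is a multiple of $u_1$. Its product with $u_1$ is $-\omega_2/4+4Q(u_1)$, which vanishes by Lemma~\ref{lem:omega}.

Let $n\ge2$, and suppose that $u_1,\dots,u_{n-1}$ and $w_n$ are known. The part of the equation of order $\eps^{n+1}$ which is orthogonal to $\cK$ says that $w_{n+1}+L_0^{-1}L_1v_n$ is a known element of $\cT$. We insert this in the projection on $\cK$ of the equation of order $\eps^{n+2}$. By \eqref{notriad}, the term $L_1v_{n+1}$ drops out, and so does $F_2(v_2,v_2)$ when $n=2$. We find that $\cM v_n$ is a known element of $\cK$. By Lemma~\ref{lem:M}, this determines $v_n$, and hence $w_{n+1}$. The bound \eqref{formal} follows because $F$ is holomorphic. \qed

\section{Proof of B) in Theorem~\ref{main}}\label{sec:B}

Fix an integer $m\ge1$, and let $d=\max(d_0,\chi m+\nu+3)$. For a large integer $i$, put $N=4^{mi}$ and divide $[2^{-i},2^{1-i}]$ into intervals of length $N^{-1/2}$. On each of them the family $u^{[\le2md]}$ satisfies {\bf H1} and {\bf H2}. By \eqref{formal}, its error is at most $C_m2^{-i(2md+1)}\le N^{-d}$, so it satisfies {\bf H3}.

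By Theorem~\ref{KAM}, there is $i(m)$ with the following property. For $i\ge i(m)$, a solution $u_\eps$ exists for all $\eps\in[2^{-i},2^{1-i})$ outside a Borel set of measure at most $2^{-mi}$, and
\[
\|u_\eps-u^{[\le n]}\|_m\le\eps^n\qquad(1\le n\le m)\ .
\]
We may take $i(m)$ strictly increasing. For $i(m)\le i<i(m+1)$ we use the construction with index $m$, and we let $\cG$ be the union of the resulting sets. Since $m\to\infty$ as $\eps\to0$, both estimates of B) follow; for the second one we use the last inequality with $n+1$ in place of $n$. On the finitely many dyadic intervals where $m<\max(s,n+1)$, we use that the proof of Theorem~\ref{KAM} bounds $\|u_\eps\|_s$ uniformly. \qed

\section{A normal form for the linearized operator}\label{sec:nf}

From now on, $I$, $N$ and $u(\eps)$ are as in Proposition~\ref{prop:inverse}, and
\[
\tau=72\ ,\qquad M=\tau+4\ .
\]
We shall need uniform bounds for only finitely many seminorms of finitely many admissible operators. These fix $r$ and $\delta$ in \eqref{regular}. We then take $r_0$ large and $\eps_0$ small. In particular $N\ge\eps_0^{-2}$ is large. Unless we say otherwise, constants do not depend on $\eps$, $N$, $I$ or $u$.

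\subsection{Lagrangian coordinates}
The derivative of $G(\eta)\psi$ in the direction $\hat\eta$ is $-G(\eta)(B\hat\eta)-\nabla\cdot(V\hat\eta)$, see \cite{Lan13}. For $\hat u=(\hat\eta,\hat\psi)$, put $\tilde\psi=\hat\psi-B\hat\eta$. Differentiating \eqref{eq}, we obtain the following identity, which holds whether or not $u$ is a solution:
\begin{equation}\label{hess}
\la L\hat u,\hat u\ra=\big\la\mathfrak a\,\hat\eta^2+2\hat\eta\,(\omega\partial_\theta+V\cdot\nabla)\tilde\psi+\tilde\psi\,G(\eta)\tilde\psi\big\ra\ ,
\end{equation}
where $\mathfrak a=1+(\omega\partial_\theta+V\cdot\nabla)B$.

As in the two-dimensional theory (\cite{IPT05,BBHM18}), we remove the transport term by a change of variables. Define $Y=y+\xi(\theta,y)$ by
\[
\omega\partial_\theta Y=V(\theta,Y)\ ,\qquad Y(\pi/2,y)=y+\eps^2\xi_*(y)\ .
\]
Since $V$ is odd about $\theta=0$ and about $\theta=\pi$, the solution $Y$ is even about both points. It is therefore $2\pi$-periodic. We have
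\[
\xi=\eps\cos\theta\,\nabla\varphi+\eps^2\xi_2+O(\eps^3)\ ,
\]
and $\xi_*$ enters $\xi_2$ additively. We choose the trigonometric polynomial $\xi_*$ so that
\begin{equation}\label{label}
\overline{\xi_2}=\tfrac18\,\varphi\nabla\varphi\ .
\end{equation}
This choice is used in Lemma~\ref{lem:symbol}. The field $\xi_*$ commutes with the reflections in {\bf S2} and has periods $\pi/\alpha$ and $\pi/\beta$. Hence composition with $Y$ preserves {\bf S1}--{\bf S3}.

We use the data
\[
b=\big(\xi,\ \eta\circ Y,\ (\mathfrak a\circ Y)/\det\nabla Y,\ \omega\big)\ .
\]
Since $u$ has degree at most $N$, \eqref{chain} shows that each derivative of $\eta$, $B$, $V$ costs a factor $N$, in any $C^j$ norm fixed before $r_0$. Flows, compositions and inverses of diffeomorphisms are smooth tame maps (\cite{Ham82}). It follows that $b$ depends smoothly on $(\eps,u)$ and satisfies \eqref{regular}, and that $Y^{-1}$ obeys the same bounds as $Y$.

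Let $\Omega$ be the multiplier equal to $|k|^{1/2}$ for $k\ne0$ and to $1$ for $k=0$. Define $z'=(z'_1,z'_2)$ by
\[
(\hat\eta\circ Y)\det\nabla Y=\Omega^{1/2}z'_1\ ,\qquad\tilde\psi\circ Y=\Omega^{-1/2}z'_2\ .
\]
Then \eqref{hess} becomes $\omega\la(J\partial_\theta+\bA')z',z'\ra$, where
\[
\bA'=\omega^{-1}\operatorname{diag}\big(\Omega^{1/2}\sigma\,\Omega^{1/2},\ \Omega^{-1/2}\Lambda\,\Omega^{-1/2}\big)\ .
\]

\subsection{Block diagonalization}
Let $h=\sqrt{\sigma\lambda}/\omega$.

\begin{lemma}\label{lem:block}
There is an admissible operator $T$ of order $0$, with admissible inverse, such that
\[
T^\top(J\partial_\theta+\bA')T=\cL\equiv J\partial_\theta+\bA\ ,\qquad\bA=A+S\ .
\]
Here $A=\bA^+$ and $S=\bA^-$ are symmetric, $A-\Op(h)$ is admissible of order $0$, and $S$ is admissible of order $-M-1$. For our data, $T$, $A$ and $S$ preserve $\cX$. At $b=b_0$ they are multipliers independent of $\theta$, and $\bA=\Omega$ on the modes $k\ne0$.
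\end{lemma}

\begin{proof}
Let $Z\in\Psi^0$ be symmetric and anticommute with $J$. Then $e^ZJe^Z=J$, so
\[
e^Z(J\partial_\theta+\bA)e^Z=J\partial_\theta+e^ZJ(\partial_\theta e^Z)+e^Z\bA e^Z\ .
\]
We first take $Z=\operatorname{diag}(1,-1)\Op\big(\frac14\log\frac{\lambda}{\sigma|k|}\big)$. This turns $\bA'$ into an operator $\bA\in\Op(h)+\Psi^0$.

Suppose now that $\bA\in\Op(h)+\Psi^0$ and $\bA^-\in\Psi^m$, with $m\le0$. Take
\[
Z=-\tfrac14\big(\Op(1/h)\bA^-+\bA^-\Op(1/h)\big)\in\Psi^{m-1/2}\ .
\]
Modulo $\Psi^{m-1/2}$, the new operator is $\bA+Z\Op(h)+\Op(h)Z\equiv\bA^+$. After $2M+2$ such steps we reach the order $-M-1$. Each step is holomorphic and commutes with translations and with the symmetries. At $b_0$, every $Z$ vanishes on the modes $k\ne0$.
\end{proof}

Let $\Phi$ be the map $z\mapsto\hat u$, where $z'=Tz$. It is a bijection of $\cX$. By Lemma~\ref{lem:scale} and the chain rule,
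\begin{equation}\label{Phi}
\Phi^\top L\Phi=\omega\cL\ ,\qquad
\|\Phi z\|_{s,N}+\|\Phi^\top z\|_{s,N}\le C_sN\|z\|_{s+1,N}\ .
\end{equation}

\subsection{An almost conserved elliptic operator}

\begin{lemma}\label{lem:P}
There is a symmetric admissible operator $P$ of order $1$ such that $W=[\cL,P]$ is admissible of order $-M$. For our data, $P$ is elliptic, $P\ge1$, and $P$ preserves $\cX$. The norms $\|P^jz\|$ and $\|\jD^jz\|$ are uniformly equivalent for $0\le j\le M$.
\end{lemma}

\begin{proof}
Let $\mathcal U(\theta)$ be the propagator from $\theta$ to $\theta+2\pi$ of the equation $\partial_\theta z=tJAz$, regarded as a formal power series in $t$. Write $\log\mathcal U=\sum_{n\ge1}t^n\Theta_n$. By Magnus' theorem \cite{Mag54}, $\Theta_n$ is an integral of a finite linear combination of iterated commutators of $n$ operators $JA(\theta_1),\dots,JA(\theta_n)$. Hence $\Theta_n$ is antisymmetric, commutes with $J$, and is admissible of order $\frac n2-(n-1)=1-\frac n2$.

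By periodicity, $\partial_\theta\mathcal U=t[JA,\mathcal U]$. The same equation holds for $\log\mathcal U$. Thus $\partial_\theta\Theta_1=0$ and $\partial_\theta\Theta_{n+1}=[JA,\Theta_n]$. The symmetric operator
\[
H=-\frac1{2\pi}J\sum_{n=1}^{2M+2}\Theta_n
\]
therefore satisfies
\[
[J\partial_\theta+A,H]=-\frac1{2\pi}[JA,\Theta_{2M+2}]\in\Psi^{-M-1/2}\ .
\]
Also $[S,H]\in\Psi^{-M-1/2}$. We take $P=1+H^2$.

The construction commutes with {\bf S2} and {\bf S3}. The time reversal which defines {\bf S1} changes $\mathcal U$ into $\mathcal U^{-1}$ and $J$ into $-J$, so it fixes $H$. At $b_0$ we have $P=1+|D|$ on the modes $k\ne0$. Ellipticity and the equivalence of norms follow by continuity in $b$.
\end{proof}

\section{Monotonicity with respect to the amplitude}\label{sec:mono}

By \eqref{near}, we have
\begin{equation}\label{taylor}
\bA=\bA_0+O(\eps)\ ,\quad\partial_\eps\bA=\bA_1+2\eps\bA_2+O(\eps^2)\ ,\quad\partial_\eps^2\bA=O(1)\ .
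\end{equation}
Here $\bA_j=A_j+S_j$ are the Taylor coefficients along the fixed family $u^{[\le3]}$. The estimates hold for $A$ in $\Psi^{1/2}$ and for $S$ in $\Psi^{-M-1}$, in the finitely many seminorms that we use.

Let $\cD$ be the space of real $z$ with the symmetries {\bf S1}--{\bf S3} such that $\jD^4z$ and $\partial_\theta z$ are in $L^2$. The operator $\cL$ is symmetric on $\cD$. The aim of this section is the following result.

\begin{proposition}\label{prop:mono}
There are $c,C>0$ such that, if $\eps\in I$, $z\in\cD$ and $\|\cL z\|\le\eps^3\|z\|$, then
\[
\la(\partial_\eps\cL)z,z\ra\ge c\,\eps\|z\|^2-C\|\cL z\|\,\|\jD^{1/2}z\|\ .
\]
\end{proposition}

We need one lemma for the high modes and one for the low modes.

\begin{lemma}\label{lem:symbol}
Write $h=|k|^{1/2}(1+\eps h_1+\eps^2h_2+\cdots)$. Then $\overline{h_2}\ge1/576$ everywhere.
\end{lemma}

\begin{proof}
Let $\hat k=k/|k|$ and $q=\hat k\cdot\nabla^2\varphi\,\hat k$. By \eqref{lambda}, up to $O(\eps^3)$,
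\[
\frac{\omega h}{|k|^{1/2}}=(\mathfrak a\circ Y)^{1/2}
\Big(1+\eps^2\cos^2\theta\,\big(|\nabla\varphi|^2-(\hat k\cdot\nabla\varphi)^2\big)\Big)^{1/4}
\Big(\frac{|k'|^2}{|k|^2}\Big)^{1/4}\ .
\]
We have
\[
\frac{|k'|^2}{|k|^2}=1-2\eps q\cos\theta+\eps^2\big(3\cos^2\theta\,|\nabla^2\varphi\,\hat k|^2-2\hat k\cdot\nabla\xi_2\,\hat k\big)+O(\eps^3)\ .
\]
Moreover $\mathfrak a\circ Y=1+\omega\partial_\theta(B\circ Y)=1-\eps\varphi\cos\theta+O(\eps^2)$, and its time average is exactly $1$. Multiplying out and averaging, we get
\begin{align*}
\overline{h_2}+\omega_2={}&-\frac{\varphi^2}{16}+\frac{\varphi q}8+\frac38|\nabla^2\varphi\,\hat k|^2-\frac{3q^2}{16}\\
&+\frac{|\nabla\varphi|^2-(\hat k\cdot\nabla\varphi)^2}8-\frac12\,\hat k\cdot\nabla\overline{\xi_2}\,\hat k\ .
\end{align*}
By \eqref{label}, the last term is $-\frac1{16}(\varphi q+(\hat k\cdot\nabla\varphi)^2)$. We have $|\nabla^2\varphi\,\hat k|\ge|q|$, $\varphi^2+|\nabla\varphi|^2\le1$ and $\varphi q+3q^2\ge-\frac1{12}$. Hence
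\[
\overline{h_2}+\omega_2\ge\frac{\varphi q+3q^2-\varphi^2-|\nabla\varphi|^2}{16}\ge-\frac{13}{192}\ .
\]
By Lemma~\ref{lem:omega}, $\overline{h_2}\ge\frac5{72}-\frac{13}{192}=\frac1{576}$.
\end{proof}

Let $\Pi_R$ be the projection onto the harmonics with $|k|\le R$ and arbitrary $j$.

\begin{lemma}\label{lem:low}
If $z\in\cD$ and $\|\cL z\|\le\eps^3\|z\|$, then $\|\Pi_Rz\|\le C_R\,\eps\|z\|$ for every $R$.
\end{lemma}

\begin{proof}
On each fixed element of $\cT$ we have $L=L_0+\eps L_1+\eps^2L_2+O(\eps^3)$, with the error measured in $H^2$. By \eqref{notriad} and \eqref{Mdef}, $\cM=\Pi(L_2-L_1L_0^{-1}L_1)$ on $\cK$.

We claim that for each $g\in\cT$ there is $\phi$, of size $O(\eps^{-2})$ in a fixed finite dimensional subspace of $\cT$, such that $L\phi=g+O(\eps)$. If $g\perp\cK$, take $\phi=L_0^{-1}g$. If $g\in\cK$, take
\begin{gather*}
v=\cM^{-1}g\ ,\qquad v'=-L_0^{-1}L_1v\ ,\qquad v''=L_0^{-1}(g-L_1v'-L_2v)\ ,\\
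\phi=\eps^{-2}v+\eps^{-1}v'+v''\ .
\end{gather*}

Let $\Phi_0$ be the value of $\Phi$ at $\eps=0$, $u=0$. It is an invertible multiplier. By \eqref{Phi}, $\cL\Phi^{-1}\phi=\Phi_0^\top g+O(\eps)$ in $L^2$. Pairing with $z$ gives
\[
|\la z,\Phi_0^\top g\ra|\le C_g\big(\eps\|z\|+\eps^{-2}\|\cL z\|\big)\le2C_g\,\eps\|z\|\ .
\]
Thus each fixed Fourier coefficient of $z$ is $O(\eps)\|z\|$.

By \eqref{taylor}, $\|(J\partial_\theta+\bA_0)\Pi_Rz\|\le C_R\,\eps\|z\|$. This bounds the part of $\Pi_Rz$ on which $|j|$ is large compared with $R$. Only finitely many harmonics remain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
If $\Gamma\in\Psi^{1/2}$ is real and symmetric, integration by parts gives
\begin{equation}\label{virial}
2\la\cL z,J\Gamma z\ra=\big\la(-\partial_\theta\Gamma+\bA J\Gamma-\Gamma J\bA)z,z\big\ra\ .
\end{equation}
We take $\Gamma=\Gamma_1+\eps\Gamma_2$, where $\Gamma_1$ will remove $\bA_1$ and $\Gamma_2$ will average $A_2$.

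The first order term of $b$ has only the harmonics $(j,\kappa)$ with $j=\pm1$ and $\kappa\in\Sigma$. Since $b\mapsto\bA$ commutes with translations, the symbol of $\bA_1^\pm$ has the form $\sum e^{i(j\theta+\kappa\cdot y)}a^\pm_{j\kappa}(k)$, with the same harmonics. Let $\Gamma_1^\pm$ have the symbol
\[
\sum_{j,\kappa}e^{i(j\theta+\kappa\cdot y)}\Big(ij-J\big(|k+\kappa|^{1/2}\mp|k|^{1/2}\big)\Big)^{-1}a^\pm_{j\kappa}(k)
\]
for $|k|\ge4$, and the symbol $0$ for $|k|<4$. For $|k|\ge4$ the difference of the square roots is less than $\frac12$ in modulus, and their sum is greater than $2$. Hence $\Gamma_1^+\in\Psi^{1/2}$ and $\Gamma_1^-\in\Psi^{-M-1}$. Let $\Gamma_1$ be the real symmetric part of $\Gamma_1^++\Gamma_1^-$. Then
\[
E=\bA_1-\partial_\theta\Gamma_1+\bA_0J\Gamma_1-\Gamma_1J\bA_0
\]
satisfies $E=\Pi_5E\Pi_5$. By Lemma~\ref{lem:low}, $\la Ez,z\ra=O(\eps^2)\|z\|^2$.

Let $\Gamma_2$ be the primitive in $\theta$, with zero average, of $2(A_2-\overline{A_2})$. Commutators of operators which commute with $J$ gain one order. Therefore the operators
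\[
(\bA-\bA_0)J\Gamma_1-\Gamma_1J(\bA-\bA_0)\ ,\qquad\eps(\bA J\Gamma_2-\Gamma_2J\bA)\ ,\qquad\eps S_2
\]
have norm $O(\eps)$ on $L^2$. Combining \eqref{taylor} and \eqref{virial}, we obtain
\[
\la(\partial_\eps\cL)z,z\ra+2\la\cL z,J\Gamma z\ra
=2\eps\la\overline{A_2}z,z\ra+O\big(\eps\|z\|^2+\eps^2\|\jD^{1/4}z\|^2\big)\ .
\]
By Lemmas~\ref{lem:block} and~\ref{lem:symbol}, $\overline{A_2}$ differs by an element of $\Psi^0$ from the square of a symmetric elliptic operator of order $\frac14$. For $\eps_0$ small, the right hand side is thus at least
\[
\eps\big(2c\,\|\jD^{1/4}z\|^2-C\|z\|^2\big)
\]
for some $c>0$. By Lemma~\ref{lem:low}, $\|z\|^2\le C_R^2\eps^2\|z\|^2+R^{-1/2}\|\jD^{1/4}z\|^2$. Taking $R$ large and then $\eps_0$ small, we get $C\|z\|^2\le c\|\jD^{1/4}z\|^2$. This proves the proposition.
\end{proof}

\section{Proof of Proposition~\ref{prop:inverse}}\label{sec:inv}

\subsection{The excluded amplitudes}
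Let $K$ range over $N,2N,4N,\dots$. We say that $\eps\in I$ is \emph{$K$-resonant} if there is $z\in\cD$ with
\begin{equation}\label{res}
\|z\|=1\ ,\qquad\|\jD^4z\|\le K^5\ ,\qquad\|\cL(\eps)z\|\le K^{-\tau}\ .
\end{equation}

\begin{lemma}\label{lem:measure}
The $K$-resonant amplitudes are contained in a set of measure at most $CK^{-3}$.
\end{lemma}

\begin{proof}
Let $z$ satisfy \eqref{res}. By interpolation $\|\jD^{1/2}z\|\le K$, and hence $\|\partial_\theta z\|\le CK$. Let $\Pi'$ be the projection onto the harmonics with $|j|\le K^{20}$ and $|k|\le K^6$. Its rank is at most $CK^{32}$, and $\|z-\Pi'z\|\le CK^{-19}$.

Consider $K$-resonant points $\eps_1,\dots,\eps_n$ in an interval of length $K^{-19}$, at mutual distances at least $K^{18-\tau}$. Let $z_1,\dots,z_n$ be the corresponding functions, and let $\cL'=\partial_\eps\cL(\eps_1)$. Since $\eps_i\ge K^{-1/2}$, Proposition~\ref{prop:mono} and \eqref{taylor} give
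\[
\la\cL'z_i,z_i\ra\ge cK^{-1/2}-CK^{-18}\ge K^{-1}\ .
\]
For $i\ne j$, the symmetry of $\cL$ gives $|\la(\cL(\eps_i)-\cL(\eps_j))z_i,z_j\ra|\le2K^{-\tau}$. Dividing by $\eps_i-\eps_j$ and using \eqref{taylor}, we get $|\la\cL'z_i,z_j\ra|\le CK^{-18}$. Also $\|\cL'z_i\|\le CK$. Therefore the matrix
\[
g_{ij}=\frac{\la\cL'z_i,\Pi'z_j\ra}{\la\cL'z_i,z_i\ra}=\delta_{ij}+O(K^{-17})
\]
is close to the identity entry by entry, while its rank is at most $CK^{32}$. The inequality $|\operatorname{tr}g|^2\le\operatorname{rank}(g)\sum|g_{ij}|^2$ gives
\[
n^2\le CK^{32}(n+n^2K^{-34})\ ,
\]
so $n\le CK^{32}$.

Taking a maximal family of points, we cover the resonant part of the interval by $CK^{32}$ intervals of length $2K^{18-\tau}$. At most $CK^{19}$ intervals of length $K^{-19}$ are needed to cover $I$. The total measure is at most $CK^{69-\tau}=CK^{-3}$.
\end{proof}

Summing over $K$, we exclude a set of measure at most $CN^{-3}\le N^{-1}$. From now on, $\eps$ is not $K$-resonant for any $K$.

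\subsection{Invertibility}
Let $\vartheta$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\vartheta_N(t)=\vartheta(t/N)\ ,\qquad \vartheta_K(t)=\vartheta(t/K)-\vartheta(2t/K)\quad(K>N)\ .
\]
These functions add up to $1$ and have Lipschitz constants at most $1$.

Fix $\theta$, and let $E_t$ be the eigenprojections of $P(\theta)$. The resolvent identity and the Helffer--Sj\"ostrand formula give the Daleckii--Krein relation
\[
E_t\,[\cL,\vartheta_K(P)]\,E_{t'}=\frac{\vartheta_K(t)-\vartheta_K(t')}{t-t'}\,E_tWE_{t'}\ ,
\]
where the quotient is $\vartheta_K'(t)$ if $t=t'$. The quotient is bounded by $1$, and it vanishes unless $\max(t,t')\ge K/2$. The operators $P^{M-2}W$ and $WP^{M-2}$ have order $-2$, so they are Hilbert--Schmidt on $\torus^2$. Summing the squared Hilbert--Schmidt norms of the blocks, we obtain
\begin{equation}\label{comm}
\|[\cL,\vartheta_K(P)]z\|\le CK^{2-M}\|z\|\ .
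\end{equation}
If $K>N$, the quotient vanishes unless $t$ or $t'$ lies in $[K/2,2K]$. The operator $P^{M+m-2}WP^{-m}$ also has order $-2$. The same argument gives, for every $m\in\integer$,
\begin{equation}\label{commm}
\|[\cL,\vartheta_K(P)]z\|\le C'_mK^{2-M-m}\|P^mz\|\qquad(K>N)\ .
\end{equation}
The constants $C'_m$ may depend on $u$; they are used only qualitatively.

Suppose that $z$ has the symmetries, that $\jD^mz\in L^2$ for some $m\in\integer$, and that $f=\cL z$ is smooth. Then $z_K=\vartheta_K(P)z$ belongs to $\cD$, and
$\|\jD^4z_K\|\le C(2K)^4\|z_K\|\le K^5\|z_K\|$.
Since $\eps$ is not $K$-resonant,
\begin{equation}\label{block}
\|z_K\|\le K^\tau\big(\|\vartheta_K(P)f\|+\|[\cL,\vartheta_K(P)]z\|\big)\ .
\end{equation}

For $z\in\cX$ we sum \eqref{block} over $K$ and use \eqref{comm}. This gives
\[
\|z\|\le N^\tau\|f\|+CN^{-1}\|P^{\tau+1}f\|+CN^{-2}\|z\|\ ,
\]
and hence
\begin{equation}\label{base}
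\|z\|\le CN^\tau|\cL z|_{\tau+1,N}\qquad(z\in\cX)\ .
\end{equation}
In particular $\cL$ is injective on $\cX$.

Let $f\in\cX$. By \eqref{base}, the symmetry of $\cL$ and the Hahn--Banach theorem, the equation $\cL z=f$ has a distributional solution with the symmetries and with $\jD^{-\tau-1}z\in L^2$. If $\jD^mz\in L^2$, then \eqref{commm} and \eqref{block} give $\|z_K\|=O(K^{-m-2})$, so $\jD^{m+1}z\in L^2$. Thus $z$ is smooth in $y$. By the equation it is smooth in $\theta$ as well. Hence $\cL$ is a bijection of $\cX$.

\subsection{Estimates of the derivatives}
Let $z\in\cX$, $f=\cL z$ and $P_N=P/N$. By Lemma~\ref{lem:scale}, $|P_Nz|_{s,N}\le C_s|z|_{s+1,N}$. Applying $\|\jD v\|\le C\|Pv\|$ to the functions $v=(\partial_y/N)^\gamma z$ and using the Leibniz rule, we also get
$|z|_{s+1,N}\le C_s(|P_Nz|_{s,N}+|z|_{s,N})$. By induction,
\begin{equation}\label{ell}
|z|_{s,N}\le C_s\big(\|P_N^sz\|+|z|_{s-1,N}\big)\qquad(s\ge1)\ .
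\end{equation}

We apply \eqref{base} to $P_N^sz$. We have $[\cL,P_N^s]=N^{-1}\sum_{i<s}P_N^iWP_N^{s-1-i}$. Lemma~\ref{lem:scale}, used for $P$ with $t=0$ and $t=-M$ and for $W$ with $t=0$, gives
\[
\|P_N^sz\|\le C_sN^\tau\big(|f|_{s+\tau+1,N}+|\jD^{-M}z|_{s+\tau,N}\big)\ .
\]
Since $M\ge\tau+1$, separating the modes $|k|\le N$ from the modes $|k|>N$ yields
\[
N^\tau|\jD^{-M}z|_{s+\tau,N}\le C_s\big(N^\tau\|z\|+|z|_{s-1,N}\big)\ .
\]
Together with \eqref{base} and \eqref{ell}, this gives by induction on $s$
\[
|z|_{s,N}\le C_sN^{2\tau}|f|_{s+\tau+1,N}\ .
\]

For the time derivatives we use $J\partial_\theta z=f-\bA z$. By Lemma~\ref{lem:scale},
\[
|(\partial_\theta/N)^{j+1}z|_{s,N}\le|(\partial_\theta/N)^jf|_{s,N}+C_{s,j}\sum_{i\le j}|(\partial_\theta/N)^iz|_{s+1,N}\ .
\]
Induction on $j$ gives $\|z\|_{s,N}\le C_sN^{2\tau}\|f\|_{s+\tau+1,N}$.

Finally, $L^{-1}=\omega^{-1}\Phi\cL^{-1}\Phi^\top$. By \eqref{Phi}, Proposition~\ref{prop:inverse} holds with $\nu=2\tau+2$. This completes the proof of Theorem~\ref{main}. \qed

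\end{document}
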